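\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\def\BC{\mathbb C}\def\BR{\mathbb R}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\cT{\mathcal T}\def\cW{\mathcal W}\def\cH{\mathcal H}\def\cN{\mathcal N}
\def\sA{\mathsf A}\def\e{\mathrm e}\def\ri{\mathrm i}\def\rd{\mathrm d}
\def\al{\alpha}\def\de{\delta}\def\ve{\varepsilon}\def\te{\theta}
\def\ka{\kappa}\def\la{\lambda}\def\vp{\varphi}\def\om{\omega}
\def\pa{\partial}\def\nb{\nabla}\def\ov{\overline}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rdiv}{div}
\DeclareMathOperator{\tr}{tr}
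\DeclareMathOperator{\rRe}{Re}

\title{\bf Uniqueness of Inverse Coefficient Problems for Non-Self-Adjoint
Evolution Equations without Geometric Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study wave, heat and time-fractional systems with smooth non-self-adjoint
lower order terms on a given compact Riemannian manifold. We prove that sources
and observations in an arbitrarily small open set determine the density and
the fractional order, and determine the damping, convection and potential up
to the natural gauge. No geometric control, convexity, analyticity or
smallness is assumed. For orders below two, a single measurement of
arbitrarily short duration suffices. The Titchmarsh convolution theorem and
time-analyticity reduce the problem to a unique continuation property for
pairs of Green kernels. We establish this property by a Hartogs-type extension
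in two space variables, guided by conformal metrics of negative curvature.

\medskip\noindent{\bf Keywords } Inverse coefficient problem, non-self-adjoint
operator, evolution equation, Titchmarsh convolution theorem, unique
continuation

\medskip\noindent{\bf AMS Subject Classifications } 35R30, 35R11, 35B60, 58J32
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension
$n\ge2$, with interior $M^\circ$ and possibly empty boundary. On functions
with values in $\BC^m$, $m\ge1$, consider the operator
\begin{equation}\label{L}
\cL f:=-\Delta_gf+b\cdot\nb f+c\,f .
\end{equation}
Here $b\cdot\nb=\sum_kb^k\pa_k$, and $b^k,c$ are smooth complex $m\times m$
matrices on which no symmetry is imposed. We deal with the problem
\begin{equation}\label{eq1}
\begin{cases}
\big(\rho(x)\pa_t^{\al(x)}+\sigma(x)\pa_t+\cL\big)u=\mu(t)h(x)
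 & \mbox{in }(0,\infty)\times M^\circ,\\
\cR u=0 & \mbox{on }(0,\infty)\times\pa M
\end{cases}
\end{equation}
with zero initial data, where $\pa_t^\al$ is the Caputo derivative and $\cR$
is the Dirichlet or the Neumann trace. The density $\rho$ is smooth and
positive. Either $\al\equiv2$ and the damping $\sigma$ is a smooth complex
matrix, or $\al\in C^\infty(M;(0,2))$ and $\sigma=0$. The known factor $\mu$
is scalar and locally integrable on $[0,\infty)$.

\begin{prob}\label{ICP}
Let $(M,g)$ and a nonempty open set $\om\subset M^\circ$ be given. Determine
$\rho,\al,\sigma,b,c$ from the restrictions to $(0,T)\times\om$ of the
solutions to \eqref{eq1} with $h\in L^2(\om)$.
\end{prob}

Absorption of waves and transport by a flow both destroy self-adjointness.
Problem \ref{ICP} asks whether these effects can be identified in an
anisotropic medium of which only a small part is accessible. There is one
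evident obstruction: replacing $u$ by $Uu$, where the invertible matrix $U(x)$
equals the identity $I$ in $\om$ and near $\pa M$, does not change the data.

For self-adjoint operators and constant orders, the boundary control method
\cite{B,BK,KKL}, which relies on Tataru's theorem \cite{Ta}, solves such
problems in any geometry and also recovers the metric. We refer to \cite{KOP}
for systems, to \cite{HLYZ,KOSY} for fractional equations and to \cite{Y} for
recent results with disjoint data. The method computes norms of waves from the
data. Without self-adjointness it only gives pairings with adjoint waves, and
geometric assumptions have been used to compensate. Kurylev and Lassas
\cite{KL} treated damping and general lower order terms, together with the
metric, under the Bardos--Lebeau--Rauch control condition. Kian, Kurylev,
Lassas and Oksanen \cite{KKLO} recovered lower order terms on a known manifold
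under controllability and convexity conditions.

Another route passes through the Calder\'on problem, as in \cite{KLLY} for
convection terms and in \cite{KSY} for variable orders. For $n\ge3$, the
classical elliptic results require a Euclidean metric and large observation
sets \cite{SU,KSU}, a conformal product structure \cite{DKSU,KU}, or real
analyticity \cite{LU}. In the plane, local data were treated for general
scalar operators in \cite{IUY}. As far as we know, Problem \ref{ICP} has
remained open for $n\ge3$ and general $(M,g,\om)$, even when the only unknown
is a scalar damping or a complex potential.

We solve it by following the scheme that Kian, Liu and Yamamoto \cite{KLY}
developed for inverse source problems. They cancel $\mu$ by the Titchmarsh
theorem, extend the resulting identity in time by analyticity, take the
Laplace transform, and conclude by unique continuation. None of these steps
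needs symmetry. For unknown coefficients, however, continuing individual
solutions is not enough in the last step. The main new work here is a
substitute for it: if the Green kernels of two operators of the form \eqref{L}
agree in $\om\times\om$, then the operators are gauge equivalent everywhere.

Several ingredients have precedents. Green kernels were continued in the
analytic category in \cite{LU}. Our continuation is modelled on cross theorems
with singularities \cite{JP}, and it uses doubly orthogonal expansions as in
\cite{Za} and H\"ormander's $L^2$ method \cite{H}. Negative curvature plays a
role similar to the one it has in \cite{GK,PS}. Work on elliptic inverse
problems is advancing quickly (see e.g.\ the announcement \cite{OAI} on
isotropic elasticity). We cannot exclude that the self-adjoint case of Theorem
\ref{t3} below, including Corollary \ref{c3}, has been obtained elsewhere,
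possibly by continuing the same kernel, and we claim no priority for that case.

Section \ref{sec-main} contains the statements. Sections \ref{sec-1} and
\ref{sec-2} reduce the evolution problems to the stationary one, which is
solved in Section \ref{sec-3}. Two technical lemmas are proved in Section
\ref{sec-app}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and Main Results}\label{sec-main}

For large $p>0$, let $G(p)$ be the inverse in $L^2(M;\BC^m)$ of
$\rho p^\al+\sigma p+\cL$ with the boundary condition $\cR$. It is the Laplace
transform of a solution operator $S(t)$. For $\al\equiv2$, the function
$v=S(t)h$ solves the homogeneous equation with $v(0)=0$ and
$\rho\,\pa_tv(0)=h$, and it grows at most exponentially by the energy
estimate. For $\al<2$, the operator $S(t)$ is constructed in Lemma \ref{lS}.

\begin{defi}
The solution with a source $F\in L^1_{\rm loc}([0,\infty);L^2(M;\BC^m))$ is
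$u(t):=\int_0^tS(t-s)F(s)\,\rd s$.
\end{defi}

For compactly supported $\mu$, this agrees with the definition by the Laplace
transform in \cite{KLY}. We use the following classical facts.
\begin{itemize}
\item[(T)] (Titchmarsh \cite[Theorem VII]{Ti}) If $\mu,v\in L^1(0,T)$ and
$\mu*v=0$ in $(0,T)$, then $\mu=0$ in $(0,\tau_1)$ and $v=0$ in $(0,\tau_2)$
for some $\tau_1,\tau_2\in[0,T]$ with $\tau_1+\tau_2\ge T$.
\item[(U)] Let $P$ be of the form \eqref{L} in a connected open set $O$, let
$K\subset O$ be compact and let $O_0\subset O$ be open and nonempty. There are
$C>0$ and $\te\in(0,1)$ such that $Pf=0$ implies
\[
\sup_K|f|\le C\|f\|_{L^2(O_0)}^\te\|f\|_{L^2(O)}^{1-\te}.
\]
In particular, a solution vanishing in $O_0$ vanishes in $O$. If $O_0,K,O$ are
concentric geodesic balls of radii $s-\ve$, $s+\ve$, $3s$, with $s$ small and
fixed, then one can take $\te\to1$ as $\ve\to0$.
\end{itemize}
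Property (U) follows from the Carleman estimate for $\Delta_g$ (see e.g.\
\cite{LL}), which applies componentwise and absorbs lower order terms. For the
last assertion, use the radial weight $\phi(r)=\e^{-\beta r}$, with $\beta$
large, in the annulus $s/2<r<3s$. It gives the exponent
$(\phi(s+2\ve)-\phi(2s))/(\phi(s-2\ve)-\phi(2s))$.

Below, $j=1,2$ labels two sets of coefficients on the same $(M,g)$, and $u_j$
is the corresponding solution. We call the two sets {\it gauge equivalent} if
there is $U\in C^\infty(M^\circ;GL_m(\BC))$ with $U=I$ in $\om$ such that
\[
\rho_1=\rho_2,\qquad\al_1=\al_2,\qquad\sigma_2=U\sigma_1U^{-1},\qquad
\cL_2=U\cL_1U^{-1}.
\]
We distinguish three cases.\medskip

{\bf Case 1 } $\al\equiv2$.

\begin{thm}\label{t1}
Let $\al_1=\al_2\equiv2$ and $\mu\not\equiv0$. If $u_1=u_2$ in
$(0,\infty)\times\om$ for all $h\in L^2(\om)$, then the two sets of
coefficients are gauge equivalent.
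\end{thm}

\begin{coro}\label{c1}
If in addition $c_1=c_2=cI$ with a scalar function $c$, then $b_1=b_2$ and
$\sigma_1=\sigma_2$.
\end{coro}

In contrast to \cite{KL,KKLO}, there may be an open set of geodesics that
never reach $\om$, and no convex foliation is needed. On the other hand, we
observe for all times, and we assume that the metric $\rho g$ governing the
waves is known up to its conformal factor. We do not treat an unknown
conformal class, or finite observation times for $\al\equiv2$.\medskip

{\bf Case 2 } $\al\in C^\infty(M;(0,2))$. This includes the heat equation.

\begin{thm}\label{t2}
Let $\al_1,\al_2\in C^\infty(M;(0,2))$, $T>0$ and $\mu\not\equiv0$ in $(0,T)$.
If $u_1=u_2$ in $(0,T)\times\om$ for all $h\in L^2(\om)$, then the two sets of
coefficients are gauge equivalent. If moreover $c_1=c_2=cI$, then $b_1=b_2$.
\end{thm}

As in \cite{KLLY,HLYZ}, the sources can be merged into one. Take
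$0=t_1<t_2<\cdots<T$ and functions $h_k$ spanning a dense subspace of
$L^2(\om)$. Let $\mu_k\in L^1(0,T)$ vanish in $(0,t_k)$ but not identically in
$(t_k,t_{k+1})$, and assume $\sum_k\|\mu_k\|_{L^1}\|h_k\|_{L^2}<\infty$.

\begin{coro}\label{c2}
The conclusions of Theorem \ref{t2} hold if $u_1=u_2$ in $(0,T)\times\om$ for
the single source $F=\sum_k\mu_kh_k$.
\end{coro}

{\bf Case 3 } The stationary equation. Let $(X,g)$ be a smooth connected
Riemannian manifold without boundary of dimension $n\ge2$, not necessarily
compact or complete. A {\it Green operator} for an operator $P$ of the form
\eqref{L} is a continuous linear map
$G:C_0^\infty(X;\BC^m)\to C^\infty(X;\BC^m)$ such that $PGf=GPf=f$ for all $f$.

\begin{thm}\label{t3}
Let $G_j$ be a Green operator for $P_j=-\Delta_g+b_j\cdot\nb+c_j$, $j=1,2$,
and let $\om\subset X$ be open and nonempty. If $G_1f=G_2f$ in $\om$ for all
$f\in C_0^\infty(\om;\BC^m)$, then there is $U\in C^\infty(X;GL_m(\BC))$ such
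that $U=I$ in $\om$ and $P_2U=UP_1$.
\end{thm}

\begin{coro}\label{c3}
Let $\Omega\subset\BR^n$ be a smooth bounded domain, let
$\Gamma\subset\pa\Omega$ be open and nonempty, and let
$\gamma_1,\gamma_2\in C^\infty(\ov\Omega)$ be positive. If the
Dirichlet-to-Neumann maps of $\rdiv(\gamma_j\nb\,\cdot\,)$ agree on $\Gamma$
for all data supported in $\Gamma$, then $\gamma_1=\gamma_2$.
\end{coro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{t1} and Corollary \ref{c1}}\label{sec-1}

In this section and the next, we take Theorem \ref{t3} for granted.

\begin{proof}[Proof of Theorem \ref{t1}]
For $h,f\in L^2(\om)$, put
\begin{equation}\label{v}
v(t):=\big((S_1(t)-S_2(t))h,f\big)_{L^2}.
\end{equation}
The hypothesis gives $\mu*v=0$ in $(0,\infty)$. Applying (T) and letting
$T\to\infty$, we get $v=0$. Taking the Laplace transform, we find for all
large $p$ that
\begin{equation}\label{GG}
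G_1(p)h=G_2(p)h\quad\mbox{in }\om,\qquad h\in L^2(\om).
\end{equation}
Set $Q_j(p):=\rho_jp^{\al_j}+\sigma_jp$. Theorem \ref{t3} with $X=M^\circ$
provides $U_p$ such that $(\cL_2+Q_2(p))U_p=U_p(\cL_1+Q_1(p))$. The first
order terms of this identity give
\begin{equation}\label{ode}
2\nb U_p=b_2U_p-U_pb_1 .
\end{equation}
Along any curve this is a linear ordinary differential equation independent of
$p$, and $U_p=I$ in $\om$. Hence $U_p=U$ is independent of $p$, and so is
\begin{equation}\label{Q}
Q_2(p)U-UQ_1(p)=U\cL_1-\cL_2U .
\end{equation}
Comparing the coefficients of $p^2$, $p$ and $1$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Applying $\cL_2U=U\cL_1$ to constant vectors yields
$(-\Delta_g+b_2\cdot\nb)(U-I)=0$. As $U=I$ in $\om$, (U) implies $U\equiv I$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{t2} and Corollary \ref{c2}}\label{sec-2}

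\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{lS}, the function \eqref{v} is integrable in $(0,T)$ and
analytic in $(0,\infty)$. Since $\mu*v=0$ and $\mu\not\equiv0$ in $(0,T)$, we
have $\tau_1<T$ in (T). Thus $v$ vanishes near $t=0$, and hence everywhere.
We obtain \eqref{GG} and \eqref{Q} as before. Now \eqref{Q} says that
$\rho_2p^{\al_2}-\rho_1p^{\al_1}$ is independent of $p$ at each point. Letting
$p\to\infty$ gives $\al_1=\al_2$ and $\rho_1=\rho_2$, so $\cL_2U=U\cL_1$. The
last assertion follows as in Corollary \ref{c1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $v_k$ be the function \eqref{v} with $h=h_k$, so that
$\sum_k\mu_k*v_k=0$ in $(0,T)$. If $v_l=0$ for $l<k$, then $\mu_k*v_k=0$ in
$(0,t_{k+1})$, and the preceding argument gives $v_k=0$. By induction and
density, \eqref{GG} holds, and we conclude as above.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
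\section{Proof of Theorem \ref{t3} and Corollary \ref{c3}}\label{sec-3}

For an $m\times m$ matrix function $H(x,y)$ on an open subset of $X\times X$,
set
\[
\sA_1H:=-\Delta_xH+b_2(x)\cdot\nb_xH+c_2(x)H,\qquad
\sA_2H:=-\Delta_yH-\rdiv_y(Hb_1(y))+Hc_1(y).
\]
If $H$ is the kernel of an operator $\cH$, these are the kernels of $P_2\cH$
and $\cH P_1$. The operators $\sA_1$ and $\sA_2$ commute. We call $H$ a
{\it double solution} if $\sA_1H=\sA_2H=0$. Double solutions are smooth, and
(U) applies to them in $x$, in $y$, and jointly through $\sA_1+\sA_2$.

Suppose that an open set $B\subset X$ carries a metric $\tilde g$ which is
conformal to $g$, complete and of negative sectional curvature $\tilde K$, and
that $B$ is simply connected. By the Cartan--Hadamard theorem, its distance
$d(x,y)$ is smooth off the diagonal, and $|\nb_xd|=|\nb_yd|=1$. In the product
metric, the second variation formula reads
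\begin{equation}\label{hess}
\Hess d(V,V)=\int_0^d\big(|J'|^2-\tilde K(J,\dot\gamma)|J|^2\big)\,\rd t,
\qquad V=(V_1,V_2).
\end{equation}
Here $\gamma$ is the geodesic from $x$ to $y$, and $J$ is the Jacobi field
whose endpoint values are the components $V_1^\perp,V_2^\perp$ normal to
$\gamma$. Thus $\Hess d$ is a positive definite form in
$(V_1^\perp,V_2^\perp)$. Our first two lemmas are set in this situation.

\begin{lem}\label{l1}
Let $z_0\in B\times B$ and $s:=d(z_0)>0$. Let $H$ be a double solution in the
part $\{d>s\}$ of a neighborhood of $z_0$. Then in a smaller neighborhood of
$z_0$ there is a double solution which equals $H$ where $d>s$.
\end{lem}

\begin{proof}
Multiplying $\sA_1$ by a function of $x$ and $\sA_2$ by a function of $y$, we
may assume that their principal parts are those of $-\Delta_{\tilde g}$. They
still commute. Choose coordinates centered at $z_0$, one of which is
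$\vp:=d-s$. Take small concentric coordinate balls $O'\Subset O$ and
$\psi\in C_0^\infty(O;[0,1])$ with $\psi=1$ in $O'$. Put
\[
\vp_t:=\vp+t\psi,\qquad\hbar:=1/\tau,\qquad
D_j:=\hbar^2\e^{\tau\vp_t}\sA_j\e^{-\tau\vp_t},\qquad
\|a\|_k^2:=\sum_{|\beta|\le k}\|(\hbar\pa)^\beta a\|^2,
\]
where $\|\cdot\|$ is the norm of $L^2(O)$.\medskip

{\bf Step 1 } We claim that there is $t_0>0$ such that, uniformly for
$0\le t\le t_0$, large $\tau$ and $a_0,a_1,a_2\in H_0^2(O)$,
\begin{align}
\hbar\,(\|a_1\|_2^2+\|a_2\|_2^2)
&\le C\big(\|D_1a_1+D_2a_2\|^2+\|D_1^*a_2-D_2^*a_1\|^2\big),\label{e1}\\
\hbar\,\|a_0\|_2^2&\le C\big(\|D_1a_0\|^2+\|D_2a_0\|^2\big).\label{e0}
\end{align}
The lower order terms of $\sA_j$ change $D_ja$ and $D_j^*a$ by
$O(\hbar\|a\|_1)$, so we may omit them. The sum of squares on the right of
\eqref{e1} equals
\begin{equation}\label{comm}
\sum_{j,k}\|D_k^*a_j\|^2+\sum_{j,k}\big([D_k^*,D_j]a_j,a_k\big).
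\end{equation}
The semiclassical principal symbol of $D_j$ is $p_j=\zeta_j\cdot\zeta_j$, where
$\zeta_1=(\xi_1+\ri\nb_x\vp_t,0)$ and $\zeta_2=(0,\xi_2+\ri\nb_y\vp_t)$.
Computing in normal coordinates, we find that the principal symbol of
$\hbar^{-1}[D_k^*,D_j]$ is
\[
q_{kj}:=\ri^{-1}\{\ov p_k,p_j\}=8\Hess\vp_t(\zeta_j,\ov\zeta_k).
\]
Let $t=0$ and $p_1=p_2=0$. Then $\xi_1\perp\nb_xd$ and $\xi_2\perp\nb_yd$ are
unit vectors. For $(z_1,z_2)\in\BC^2$, the normal components of
$z_1\zeta_1+z_2\zeta_2$ are $z_1\xi_1$ and $z_2\xi_2$. By \eqref{hess}, the
Hermitian matrix $(q_{kj})$ is therefore positive definite at such points.

For large $|\xi|$ we have $|p_1|^2+|p_2|^2\ge c|\xi|^4$ and
$q_{kj}=O(|\xi|^2)$. By compactness, for some $\Lambda>0$,
\[
\Lambda(|p_1|^2+|p_2|^2)I+(q_{kj})\ge c(1+|\xi|)^4I
\quad\mbox{on }\ov O\times\BR^{2n},
\]
and this persists for $0\le t\le t_0$ if $t_0$ is small. When
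$\hbar\Lambda\le1$, multiplying the first sum in \eqref{comm} by
$\hbar\Lambda$ does not increase it. G\aa rding's inequality for positive
definite symbols then gives \eqref{e1}. The diagonal entries give \eqref{e0}
in the same way, since $\|D_ja_0\|^2=\|D_j^*a_0\|^2+([D_j^*,D_j]a_0,a_0)$.
\medskip

{\bf Step 2 } Fix $\ve\in(0,t_0)$ so small that $O'$ meets $\{\vp>\ve\}$. Let
$f$ be $H$ times a smooth function of $\vp$ which is $0$ for $\vp\le\ve/2$ and
$1$ for $\vp\ge\ve$. Define
\[
E(t):=\min\big\{\|\e^{\tau\vp_t}\sA_1F\|^2+\|\e^{\tau\vp_t}\sA_2F\|^2
\ \big|\ F\in f+H_0^2(O)\big\}.
\]
The minimum is attained by \eqref{e0}. Taking $F=f$ shows
$E(0)\le C\e^{2\tau\ve}$.

For the minimizer $F$, put $a_1:=\e^{\tau\vp_t}\sA_2F$,
$a_2:=-\e^{\tau\vp_t}\sA_1F$ and $a:=(a_1,a_2)$. Commutativity and the
Euler--Lagrange equation give, respectively,
\[
D_1a_1+D_2a_2=0,\qquad D_1^*a_2-D_2^*a_1=0\quad\mbox{in }O.
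\]
This system is elliptic. Interior estimates on balls of radius $\hbar$ bound
the $L^2$ norm of $\hbar\nb a$ on any fixed compact subset of $O$ by
$C\|a\|$. Apply \eqref{e1} to $\psi_1a$, where $\psi_1\in C_0^\infty(O)$
equals $1$ on $\supp\psi$. The right side contains only commutators with
$\psi_1$ and is $O(\hbar^2\|a\|^2)$. Hence
\[
\int_{\supp\psi}|a|^2\le C\hbar\,E(t).
\]
For $t\le t'\le\min(t+\hbar,t_0)$, we use $F$ as a competitor for $E(t')$:
\[
E(t')\le\int_O\e^{2\psi}|a|^2\le(1+C\hbar)E(t).
\]
After $\lceil t_0/\hbar\rceil$ such steps we arrive at
\begin{equation}\label{E}
E(t_0)\le CE(0)\le C\e^{2\tau\ve},
\end{equation}
with constants independent of $\tau$.\medskip

{\bf Step 3 } For large integers $\tau$, let $F_\tau$ be the minimizer at
$t=t_0$. Both $F_{\tau+1}-F_\tau$ and $F_\tau-f$ belong to $H_0^2(O)$. By
\eqref{e0}, \eqref{E} and $\vp\le\vp_{t_0}$,
\[
\|\e^{\tau\vp_{t_0}}(F_{\tau+1}-F_\tau)\|+\|\e^{\tau\vp}(F_\tau-f)\|
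\le C\e^{\tau\ve}.
\]
Thus $F_\tau$ converges locally in $L^2$ on $O\cap\{\vp_{t_0}>\ve\}$. This set
contains $z_0$ and the half ball $O'\cap\{\vp>0\}$. The limit is a double
solution by \eqref{E}, and it equals $f=H$ where $\vp>\ve$. By (U), it equals
$H$ in the whole half ball.
\end{proof}

\begin{lem}\label{l2}
Let $\cW\subset B\times B$ be open, $K\subset B$ compact and $s_0>0$. Assume
$(K\times K)\cap\{d>s_0\}\subset\cW$. Then every double solution in
$\cW\setminus(K\times K)$ extends uniquely to a double solution in
$\cW_{s_0}$, where $\cW_s:=\cW\setminus\big((K\times K)\cap\{d\le s\}\big)$.
\end{lem}

\begin{proof}
Let $s\ge s_0$. The support in $\cW_s$ of the difference of two extensions is
a relatively closed subset of $(K\times K)\cap\{d>s\}$, and it is open by (U).
If it were nonempty, $d$ would attain a maximum on it, contradicting
$\nb d\ne0$. So extensions are unique. An extension exists trivially for large
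$s$, and hence there is a least $s\ge s_0$ admitting an extension $H$ to
$\cW_s$.

Suppose $s>s_0$, and let $z\in\Sigma:=(K\times K)\cap\{d=s\}$. Lemma \ref{l1}
gives a double solution $H_z$ in a product of balls
$O_1\times O_2\subset\cW$ around $z$, with $H_z=H$ where $d>s$. Since
$\nb_xd\ne0$ and $\nb_yd\ne0$, both slices $\{x\}\times O_2$ and
$O_1\times\{y\}$ meet $\{d>s\}$ when $(x,y)$ is close to $z$. If moreover
$(x,y)\notin K\times K$, one of these slices is disjoint from $K\times K$, and
$H_z=H$ on it by (U). Thus $H_z=H$ on the intersection of $\cW_s$ with a small
geodesic ball around $z$. Denote its radius by $3\ve_z$.

If two of the balls with radii $\ve_{z'}\le\ve_z$ meet, the smaller one lies
in the ball of radius $3\ve_z$ around $z$. It is connected and meets
$\{d>s\}$, so $H_z=H_{z'}$ on it. The functions $H_z$ therefore extend $H$ to
a neighborhood of $\Sigma$. By compactness, $H$ extends to $\cW_{s'}$ for some
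$s'<s$, a contradiction.
\end{proof}

Next we construct suitable metrics. Take coordinates centered at a point of
$X$ such that $|\nb x_n|_g=1$, and write $B_r:=\{|x|<r\}$. Let
$\chi(t):=\e^{-1/t}$ for $t>0$ and $\chi(t):=0$ otherwise. For $0<\de<r$ and
$\la\ge0$, define in $B_{4r}$
\begin{equation}\label{metric}
\eta:=\chi(\de-x_n),\qquad w:=-\log(16r^2-|x|^2)+\la\eta,\qquad
g_\la:=\e^{2w}g .
\end{equation}

\begin{lem}\label{l3}
If $r$ is small, then for all $\de\in(0,r)$ and $\la\ge0$ the metric $g_\la$
is complete and its sectional curvatures are at most $-\e^{-2w}$.
\end{lem}

\begin{proof}
Completeness is clear. For a tangent $2$-plane $\Pi$, let $\nb_\Pi$ and
$\nb^\perp$ be the components of the $g$-gradient in $\Pi$ and normal to it.
The sectional curvatures satisfy
\[
-\e^{2w}K_{g_\la}(\Pi)=\tr_\Pi\Hess w+|\nb^\perp w|^2-K_g(\Pi).
\]
Write $w=w_0+\la\eta$ and $a:=\la\chi'(\de-x_n)\ge0$, and let $C_0>0$ bound
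$|\Hess x_n|$ near $0$. We have $\chi''=(t^{-2}-2t^{-1})\chi'\ge2C_0\chi'$ for
$0<t\le5r$ if $r$ is small. Hence
\begin{align*}
\tr_\Pi\Hess w&\ge\tr_\Pi\Hess w_0-2C_0a+2C_0a|\nb_\Pi x_n|^2,\\
|\nb^\perp w|^2&\ge2C_0|\nb^\perp w|-C_0^2
\ge2C_0a|\nb^\perp x_n|^2-2C_0|\nb w_0|-C_0^2 .
\end{align*}
The terms containing $a$ cancel in the sum. Finally,
$\Hess w_0\ge c(16r^2-|x|^2)^{-1}g$ and $|\nb w_0|\le Cr(16r^2-|x|^2)^{-1}$.
Thus $-\e^{2w}K_{g_\la}\ge c'r^{-2}-C\ge1$ for small $r$.
\end{proof}

Fix such $r,\de$, and let $d=d_\la$ be the distance of $g_\la$. Put
\[
\cT_\la:=\{(x,y)\mid x\in\ov{B_{2r}},\ |x-y|\le\la^{-3}\},\qquad
\ka:=\e^{-2w(x)}.
\]
Since $|\nb w|\le C\la$ in $B_{3r}$, there is $C_1$ such that for large $\la$,
\begin{equation}\label{comp}
C_1^{-1}\e^{\la\eta(x)}|x-y|\le d(x,y)\le\tfrac12C_1\e^{\la\eta(x)}|x-y|
\quad\mbox{in }\cT_\la.
\end{equation}
The following estimate is proved in Section \ref{sec-app}.

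\begin{lem}\label{l4}
There are $C,N_0,\la_0$ such that for all $N\ge N_0$, $\la\ge\la_0$, $\ve>0$
and all smooth functions $u$ on $\{d\ge\ve\}$ supported in $\cT_\la$,
\[
N\int_{d>\ve}\ka\,(d-\ve)^{2N}\big(|\nb u|^2+d^{-2}|u|^2\big)
\le C\int_{d>\ve}(d-\ve)^{2N}\big(|\Delta_xu|^2+|\Delta_yu|^2\big).
\]
Here gradients, Laplacians and volume are those of $g_\la$ and
$g_\la\oplus g_\la$. No condition is imposed on $u$ at $d=\ve$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t3}]
The operator $G_j$ differs from a pseudodifferential parametrix of $P_j$ by a
smoothing operator. Its kernel $G_j(x,y)$ is thus locally integrable in $y$
and smooth for $x\ne y$, and locally $|G_j|+|\nb G_j|\le C\dist(x,y)^{-n}$.

We record a simple observation. If a row vector $v$ satisfies $vG_1(x,y)=0$
for a fixed $x$ and all $y$ in a nonempty open set, then this holds for all
$y\ne x$ by (U). Since $G_1P_1=I$, it follows that $v=0$.\medskip

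{\bf Step 1 } We set up a continuation argument. Let $\om_0\Subset\om$ be a
ball. Call a point {\it good} if in some neighborhood of it there is a smooth
invertible $U$ such that
\begin{equation}\label{good}
P_2U=UP_1,\qquad U(x)G_1(x,y)=G_2(x,y)\quad(y\in\om_0,\ y\ne x).
\end{equation}
By the observation, $U(x)$ is unique, so $U$ is well defined on the open set
of good points. For $f\in C_0^\infty(\om)$ we have $G_2P_1f=f$ in $\om$, and
hence $P_1f=P_2f$. So all points of $\om$ are good, with $U=I$.

Let $\cO$ be the component of the good set containing $\om_0$. It suffices to
show $\cO=X$. For $x\in\cO$, both $U(x)G_1(x,y)$ and $G_2(x,y)U(y)$ are
annihilated by $\sA_2$ for $y\in\cO\setminus\{x\}$. They agree for $y\in\om_0$,
and hence for all such $y$. Therefore
\begin{equation}\label{H}
H(x,y):=\begin{cases}U(x)G_1(x,y),&x\in\cO,\\ G_2(x,y)U(y),&y\in\cO\end{cases}
\qquad(x\ne y)
\end{equation}
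is a well-defined double solution.

Suppose $\cO\ne X$. Then there are $x_0\in\pa\cO$ and a small closed geodesic
ball contained in $\cO\cup\{x_0\}$, with $x_0$ on its boundary. Take
coordinates centered at $x_0$ in which $x_n$ is the signed distance to this
ball, negative inside. Fix $r$ as in Lemma \ref{l3}, so small that
$\ov{B_{4r}}\cap\ov{\om_0}=\emptyset$. We will reach a contradiction by
showing that $x_0$ is good.\medskip

{\bf Step 2 } Let $A:=B_{3r}\setminus\ov{B_{2r}}$. We extend $H$ to
$(V\times A)\cup(A\times V)$ for some ball $V\subset B_r$ around $x_0$.

The map $L^2(\om_0)\ni h\mapsto G_1h|_{B_r}\in L^2(B_r)$ has a smooth kernel,
so its nonzero singular values $s_k$ decay faster than any power of $k$. Let
$(h_k),(e_k)$ be its orthonormal singular vectors, with $G_1h_k=s_ke_k$ in
$B_r$. Put
\[
\psi_k(y):=\int_{B_r}e_k(x)^*G_1(x,y)\,\rd V_g(x),\qquad f_k:=s_k^{-1}G_2h_k.
\]
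In the connected set $X\setminus\ov{B_r}$, the rows $\psi_k$ are locally
uniformly bounded and satisfy $\sA_2\psi_k=0$. Also
$\|\psi_k\|_{L^2(\om_0)}=s_k$. By (U), $|\psi_k|\le Cs_k^{2\te}$ in $A$ for
some $\te>0$. If $e\in L^2(B_r)$ is orthogonal to all $e_k$, the row
associated with $e$ vanishes in $\om_0$, and hence in $A$. Consequently,
\[
G_1(\,\cdot\,,y)=\sum_ke_k\psi_k(y)\quad\mbox{in }L^2(B_r),\qquad y\in A.
\]

In $B_r$ we have $P_2f_k=0$ and $|f_k|\le Cs_k^{-1}$. Moreover $f_k=Ue_k$ in
$\cO\cap B_r$, so the $f_k$ are bounded in $L^2$ on compact subsets of
$\cO\cap B_r$. Apply the last assertion of (U) to a much smaller ball in $\cO$
with $x_0$ on its boundary. It gives $|f_k|\le Cs_k^{-\te}$ in a ball $V$
around $x_0$.

Hence $\sum_kf_k(x)\psi_k(y)$ converges uniformly in $V\times A$ to a double
solution. It agrees with \eqref{H} when $x\in\cO$. By (U) in $x$, it also
agrees with \eqref{H} when $y\in\cO$. Transposing the operators and exchanging
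the indices $1,2$, we obtain the extension to $A\times V$, after shrinking
$V$.\medskip

{\bf Step 3 } We extend $H$ to all pairs of distinct points near $x_0$. By
compactness, there is $\de\in(0,r)$ such that
\begin{equation}\label{cap}
(\ov{B_{3r}}\setminus\cO)\cap\{x_n\le\de\}\subset V .
\end{equation}
Use this $\de$ in \eqref{metric}. Set $K:=\ov{B_{2r}}\setminus\cO$ and
\[
\cW:=\{(x,y)\in B_{3r}\times B_{3r}\mid x\ne y,\mbox{ and }
x\in\cO\cup V\mbox{ or }y\in\cO\cup V\}.
\]
By Steps 1 and 2, $H$ is defined in $\cW\setminus(K\times K)$.

Two points of $\ov{B_{2r}}\cap\{x_n\ge\de\}$ are joined by a segment on which
$\eta=0$. Their $g_\la$-distance is thus at most a constant $s_0$ independent
of $\la$. By \eqref{cap}, $(K\times K)\cap\{d_\la>s_0\}\subset\cW$. Lemmas
\ref{l2} and \ref{l3} now extend $H$ to
$\cW\setminus((K\times K)\cap\{d_\la\le s_0\})$. These sets increase with
$\la$, and the extensions are compatible by uniqueness. If $x\ne y$ and
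$\eta(x)>0$, then $d_\la(x,y)\to\infty$ as $\la\to\infty$. So $H$ is a double
solution in
\[
\{(x,y)\in B_{3r}\times B_{3r}\mid x\ne y,\ \eta(x)>0\}.
\]

{\bf Step 4 } We show that $H$ grows at most polynomially at the diagonal near
$x_0$. Let $\eta_0:=\eta(x_0)>0$. For $a,s>0$, let $\cN(a,s)$ be $1$ plus the
$H^1$ norm of $H$, in the fixed coordinates, over
\[
\{(x,y)\mid x\in B_{2r},\ \eta(x)>s,\ a<|x-y|<r/2\}.
\]
It is finite by Step 3. We claim that for large $\la$ and $0<s<s'\le\eta_0$,
\begin{equation}\label{rec}
\cN\big(2C_1^2\la^{-3}\e^{-\la(s'-s)},s'\big)
\le\e^{C\la}\cN\big(\tfrac12\la^{-3},s\big),
\end{equation}
where $C$ is independent of $\la,s,s'$.

Put $\tilde H:=\e^{-k(w(x)+w(y))}H$ with $k=(n-2)/2$. The identity
\[
\Delta_{g_\la}(\e^{-kw}f)
=\e^{-(k+2)w}\big(\Delta_g-k\Delta_gw-k^2|\nb w|_g^2\big)f
\]
shows that in $\cT_\la$, with the conventions of Lemma \ref{l4},
\begin{equation}\label{ineq}
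|\Delta_x\tilde H|^2+|\Delta_y\tilde H|^2
\le C\ka\big(|\nb\tilde H|^2+\ka\la^4|\tilde H|^2\big)
\le C\ka\big(|\nb\tilde H|^2+d^{-2}|\tilde H|^2\big).
\end{equation}
Here we used $\ka d^2\le C\la^{-6}$, and $C$ does not depend on $\la$.

Choose $\chi_1\in C_0^\infty(B_{2r})$ equal to $1$ near $\ov V$, and
$\chi_2\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Set
\[
u:=\chi_1(x)\chi_2(\la^3|x-y|)\tilde H,\qquad\ve:=C_1\la^{-3}\e^{\la s}.
\]
By \eqref{comp}, in $\cT_\la\cap\{d\ge\ve\}$ we have $\eta(x)>s$ and
$|x-y|\ge\e^{-C\la}$. Hence Lemma \ref{l4} applies to $u$. Fix $N$,
independently of $\la$, so large that the terms coming from \eqref{ineq} are
absorbed by the left side.

The remaining terms contain derivatives of the cutoffs, and all their weights
are at most $\e^{C\la}$. Those containing derivatives of $\chi_2$ are bounded
by $\e^{C\la}\cN(\frac12\la^{-3},s)^2$. If $x\in\ov{B_{2r}}\setminus V$ and
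$\eta(x)>0$, then $x$ lies in a fixed compact subset of $\cO$ by \eqref{cap}.
There \eqref{H} gives $|H|+|\nb H|\le C|x-y|^{-n}$. So the terms containing
derivatives of $\chi_1$ are at most $\e^{C\la}$, and so is the contribution of
$\{\chi_1\ne1\}$ to the left side of \eqref{rec}.

The region $|x-y|>\frac12\la^{-3}$ contributes at most
$\cN(\frac12\la^{-3},s)$ to the left side of \eqref{rec}. In the rest of the
set defining that side, both cutoffs equal $1$ and $d\ge2\ve$ by \eqref{comp},
so all weights are at least $\e^{-C\la}$. This proves \eqref{rec}.

Now let $\la_i:=2^i$ and $s_{i+1}:=s_i+\la_i^{-1}\log(32C_1^2)$. Start with
$s_{i_0}:=\eta_0/4$, where $i_0$ is so large that all $s_i\le\eta_0/2$. By
\eqref{rec},
\[
\cN(\tfrac12\la_{i+1}^{-3},s_{i+1})\le\e^{C\la_i}\cN(\tfrac12\la_i^{-3},s_i),
\]
and hence $\cN(\frac12\la_i^{-3},\eta_0/2)\le C'\e^{C\la_i}$. Applying
\eqref{rec} once more, with $s=\eta_0/2$ and $s'=3\eta_0/4$, we get
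\[
\cN(\e^{-\la_i\eta_0/4},3\eta_0/4)\le C'\e^{2C\la_i}
\]
for large $i$. Thus $\cN(a,3\eta_0/4)$ is bounded by a power of $1/a$ as
$a\to0$. Interior elliptic estimates give an integer $l$ and a ball $V_1$
around $x_0$ such that
\begin{equation}\label{temp}
|\pa^\beta H(x,y)|\le C_\beta|x-y|^{-l-|\beta|},\qquad x,y\in V_1,\ x\ne y .
\end{equation}

{\bf Step 5 } We extract the gauge. Take a smaller concentric ball $V_0$ and
$\chi_3\in C_0^\infty(V_1)$ equal to $1$ in $V_0$. For
$f\in C_0^\infty(V_0;\BC^m)$ and $x\in V_0$, let $j_xf$ be the Taylor
polynomial of $f$ at $x$ of degree $l+4$, and put
\[
\cH f(x):=\int H(x,y)\chi_3(y)\big(f(y)-j_xf(y)\big)\,\rd V_g(y).
\]
By \eqref{temp}, $\cH$ is an operator of finite order with values in
$C^4(V_0)$. Its kernel equals $H$ off the diagonal. The kernels of $\cH P_1$
and $P_2\cH$ are thus supported on the diagonal. So both are differential
operators with $C^2$ coefficients, and $P_2(\cH P_1)=(P_2\cH)P_1$.

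The coefficient of $\pa_n^2$ in $P_1$ is a nonzero scalar. We can therefore
divide by $P_1$ and write $\cH P_1=E+E'P_1$, where $E,E'$ are differential
operators with $C^2$ coefficients and $E$ has degree at most one in $\pa_n$.
The remainder $E$ is unique at each point. For $x\in\cO\cap V_0$, the
functional $f\mapsto\cH f(x)-U(x)G_1f(x)$ is supported at $x$ by \eqref{H}.
Since $G_1P_1=I$, we conclude that
\begin{equation}\label{inter}
E=U\mbox{ in }\cO\cap V_0,\qquad P_2E-EP_1=E''P_1\mbox{ in }V_0
\end{equation}
for a differential operator $E''$ with continuous coefficients.

Suppose that $E$ has order $k\ge1$ in $V_0$, with leading part $e(x,\pa)$,
$e\not\equiv0$. The operator $P_2E-EP_1$ has order at most $k+1$, and by
\eqref{inter} its symbol of that order is divisible by $|\xi|_g^2$. This means
\begin{equation}\label{kill}
\sum_{i,j}g^{ij}\xi_i\,\pa_{x_j}e(x,\xi)\equiv(\mathcal B(x)e)(\xi)
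\pmod{|\xi|_g^2},
\end{equation}
where $\mathcal B(x)$ is smooth and acts linearly on the coefficients of $e$.
Moreover $e=0$ in $\cO\cap V_0$. We show that \eqref{kill} forces $e\equiv0$.

Let $n\ge3$. Then $|\xi|_g^2$ is irreducible, and it divides no nonzero
polynomial of degree at most one in $\xi_n$. So the symbol
$\mathsf s(\zeta):e\mapsto(\zeta\cdot\xi)e\bmod|\xi|_g^2$ of the system
\eqref{kill} is injective for every $\zeta\in\BC^n\setminus\{0\}$. In
particular, $e$ is smooth. At any given point, apply the Nullstellensatz to
the maximal minors of $\mathsf s$. By Cramer's rule there is $\nu$ such that
each $\zeta^\beta I$, $|\beta|=\nu$, is a polynomial left multiple of
$\mathsf s(\zeta)$. Thus \eqref{kill}, differentiated $\nu-1$ times, can be
solved for all derivatives of $e$ of order $\nu$ at that point, and hence near
it. The $(\nu-1)$-jet of $e$ then obeys a homogeneous linear ordinary
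differential equation along segments. The set where $e$ vanishes to infinite
order is therefore open and closed in $V_0$, and $e\equiv0$.

Let $n=2$. Then $e$ is determined by its values $e_\pm$ at two smooth
conjugate null covectors. In isothermal coordinates, \eqref{kill} gives
$|\ov\pa v|\le C|v|$ locally for $v=(e_+,\ov{e_-})$. Carleman's unique
continuation theorem for this inequality yields $e\equiv0$.

In both cases we have a contradiction, so $E$ is multiplication by a matrix
$E(x)$. Then $P_2E-EP_1$ has order at most one, and \eqref{inter} gives
$P_2E=EP_1$. In particular, $E$ solves \eqref{ode}, so it is smooth and has
constant rank. As $E=U$ in $\cO\cap V_0$, it is invertible. For $y\in\om_0$,
both $E\,G_1(\,\cdot\,,y)$ and $G_2(\,\cdot\,,y)$ are annihilated by $P_2$ in
$V_0$. They agree in $\cO\cap V_0$, and hence in $V_0$. Thus \eqref{good}
holds in $V_0$, which contradicts $x_0\in\pa\cO$.
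\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
By the local boundary determination theorem of Kohn and Vogelius \cite{KV},
all derivatives of $\gamma_1-\gamma_2$ vanish on $\Gamma$. Enlarge $\Omega$ to
a smooth domain $X$ by pushing a compact part of $\Gamma$ outwards. Extend
$\gamma_1,\gamma_2$ to smooth positive functions that agree in
$\om:=X\setminus\ov\Omega$.

Let $G_jf\in H_0^1(X)$ solve $-\rdiv(\gamma_j\nb G_jf)=\gamma_jf$. This is a
Green operator for $P_j=-\Delta-\nb\log\gamma_j\cdot\nb$. For
$f\in C_0^\infty(\om)$, replace $G_1f$ in $\Omega$ by the
$\gamma_2$-solution with the same trace. Traces on $\pa\Omega$ of functions in
$H_0^1(X)$ are supported in $\Gamma$, so the hypothesis shows that the result
is a weak solution for $\gamma_2$ in $X$. Hence $G_1f=G_2f$ in $\om$. Theorem
\ref{t3} and the proof of Corollary \ref{c1} give
$\nb\log\gamma_1=\nb\log\gamma_2$. Since $\gamma_1=\gamma_2$ in $\om$, the
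corollary follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}\label{sec-app}

We first construct the solution operator used in Case 2.

\begin{lem}\label{lS}
Let $\al\in C^\infty(M;(0,2))$ and $\sigma=0$. There are $\beta,p_0>0$ and an
analytic family $S(t)$, $t>0$, of bounded operators on $L^2(M;\BC^m)$ such
that $\|S(t)\|\le Ct^{\beta-1}\e^{p_0t}$ and the Laplace transform of $S$ is
$G(p)$ for $p>p_0$.
\end{lem}

\begin{proof}
Let $\al_-$ and $\al_+$ be the minimum and maximum of $\al$. Fix
$\te\in(\pi/2,\pi)$ with $\al_+\te<\pi$. For $|\arg p|\le\te$ and $|p|\ge1$,
\[
\rRe\Big[\e^{-\ri\al_+(\arg p)/2}\int_M\big(|\nb f|^2+\rho p^\al|f|^2\big)\Big]
\ge\cos\frac{\al_+\te}2\int_M\big(|\nb f|^2+\rho|p|^{\al_-}|f|^2\big).
\]
For large $|p|$, this absorbs the terms with $b$ and $c$. By the Lax--Milgram
theorem, $G(p)$ is holomorphic with $\|G(p)\|\le C|p|^{-\al_-}$ near the
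sector $\{|\arg(p-p_0)|\le\te\}$, if $p_0$ is large. Define
$S(t):=(2\pi\ri)^{-1}\int\e^{pt}G(p)\,\rd p$, integrating upwards along the
boundary of this sector. The integral converges locally uniformly for
$|\arg t|<\te-\pi/2$, and it obeys the stated bound with
$\beta=\min(\al_-,1/2)$. Fubini's theorem and Cauchy's formula identify its
Laplace transform.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
We may take $u$ real and scalar. Constants below are independent of
$N,\la,\ve$. Put
\[
L:=\Delta_x-\Delta_y,\qquad R:=(\nb_xd,\nb_yd),\qquad Z:=(\nb_xd,-\nb_yd).
\]
Then $|R|^2=|Z|^2=2$ and $Zd=0$. Let $\nb_T$ be the gradient tangential to the
level sets of $d$, so that $|\nb u|^2=|\nb_Tu|^2+\frac12(Ru)^2$. Set
\[
\vp:=N\log(d-\ve),\qquad W:=\ka d\,\e^{2\vp}.
\]
With primes denoting derivatives in $d$, we have $\vp'\ge N/d$ and
$\vp''=-\vp'^2/N$. All integrals are over $\{d>\ve\}$. For large $N$, no
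boundary terms arise at $d=\ve$.\medskip

{\bf Step 1 } We collect geometric bounds in $\cT_\la$. Given $x$, put
$\ell:=\e^{w(x)}/\la$. Since $|\pa^\beta w|\le C_\beta\la$, the metrics
$\ell^{-2}g_\la$, written in the coordinates $\la(\,\cdot-x)$, are uniformly
positive and bounded in $C^\infty$ on the unit ball. Moreover,
\begin{equation}\label{scale}
\ka=(\la\ell)^{-2},\qquad d/\ell\le C\la^{-2},\qquad\ka d^2\le1,\qquad
|\Hess d|+|\nb\log\ka|\le C/d .
\end{equation}
The function $L(d^2)=2d\,Ld$ is smooth, and it is odd under the exchange of
$x$ and $y$. It vanishes to second order on the diagonal, because
$\Delta_x(d^2)=2n+O(d^2/\ell^2)$. Being odd, it vanishes to third order.
Rescaling gives
\begin{equation}\label{Ld}
|\nb^jLd|\le Cd^{2-j}\ell^{-3},\qquad j=0,1,2.
\end{equation}
Along the geodesic from $x$ to $y$, the curvature is at most $-\ka/2$ by Lemma
\ref{l3}. From \eqref{hess} and $\ka d^2\le1$ we obtain
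\begin{equation}\label{hess2}
\Hess d(V,V)\ge\frac\ka2\int_0^d\big(d^2|J'|^2+|J|^2\big)\,\rd t
\ge c\,\ka d\,\big(|V_1^\perp|^2+|V_2^\perp|^2\big).
\end{equation}

{\bf Step 2 } We estimate the tangential derivatives by means of $L$. Let
$v:=\e^\vp u$. As $Zd=0$,
\[
\e^\vp Lu=Lv-Yv,\qquad Yv:=2\vp'Zv+(L\vp)v,\qquad L\vp=\vp'Ld .
\]
Integrating the cross term by parts, with $V:=(\nb_xv,-\nb_yv)$, gives
\[
\int\e^{2\vp}(Lu)^2=\int\Big((Lv)^2+(Yv)^2+4\vp'\Hess d(V,V)
+4\vp''(Zv)^2-(L^2\vp)v^2\Big).
\]
For $N\ge4$ we have $(Yv)^2+4\vp''(Zv)^2\ge\vp'^2(Zv)^2-(L\vp)^2v^2$, and
$\vp'^2\ge\ka d\vp'$. Furthermore,
$L^2\vp=\vp'L^2d+2\vp''Z(Ld)+\vp''(Ld)^2$. Hence \eqref{scale} and \eqref{Ld}
imply
\[
(L\vp)^2+|L^2\vp|\le C\vp'^2d\,\ell^{-3}
=C\ka d\vp'^3\,\frac{\la^2}{\ell\vp'}\le\frac CN\,\ka d\vp'^3 .
\]
The tangent space to a level set of $d$ is spanned by $Z$ and the directions
normal to the geodesic, and $\nb_Tv=\e^\vp\nb_Tu$. With \eqref{hess2} we get
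\begin{equation}\label{a1}
\int\vp'W|\nb_Tu|^2\le C\int\e^{2\vp}(Lu)^2+\frac CN\int\vp'^3Wu^2 .
\end{equation}

{\bf Step 3 } We recover the remaining derivative from
$\Delta:=\Delta_x+\Delta_y$. By \eqref{scale},
$\nb(WR)=2\vp'W\,R\otimes R+O(\vp'W/N)$. The Rellich identity therefore gives
\begin{align*}
2\int W(Ru)\Delta u
&=\int\Big(\rdiv(WR)|\nb u|^2-2\langle\nb_{\nb u}(WR),\nb u\rangle\Big)\\
&=\int\vp'W\Big(8|\nb_Tu|^2-\big(4+O(1/N)\big)|\nb u|^2\Big).
\end{align*}
Since $W/\vp'\le\e^{2\vp}$, the Cauchy--Schwarz inequality yields, for large
$N$,
\begin{equation}\label{a2}
\int\vp'W|\nb u|^2\le C\int\vp'W|\nb_Tu|^2+C\int\e^{2\vp}(\Delta u)^2 .
\end{equation}
Finally, $\rdiv(\vp'^2WR)=(4+O(1/N))\vp'^3W$. Multiplying by $u^2$ and
integrating by parts, we find
\begin{equation}\label{a3}
\int\vp'^3Wu^2\le C\int\vp'W|\nb u|^2 .
\end{equation}
For large $N$, \eqref{a1}--\eqref{a3} combine to give
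\[
\int\vp'W\big(|\nb u|^2+\vp'^2u^2\big)
\le C\int\e^{2\vp}\big((\Delta_xu)^2+(\Delta_yu)^2\big).
\]
The lemma follows from $\vp'W\ge N\ka\,\e^{2\vp}$ and $\vp'\ge1/d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
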